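\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\n}{\mathfrak n}
\newcommand{\vac}{\mathbf 1}
\newcommand{\e}{\epsilon}
\newcommand{\bt}{\boxtimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\begin{center}
{\Large\bf The triplet algebra $\W(p)$ and the classification of $C_2$-cofinite vertex operator algebras with $c=c_{1,p}$ and $\tilde c\le 1$}
\end{center}
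\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $p\geq 2$ be an integer. It is proved that the simple, self-dual, $C_2$-cofinite vertex operator algebras of CFT type with central charge $1-6(p-1)^2/p$ and effective central charge at most $1$ are exactly the orbifolds $\W(p)^\Gamma$ of the triplet algebra by the finite subgroups $\Gamma$ of $PSL_2(\C)$. This ADE classification is the logarithmic counterpart of the classification of rational vertex operator algebras with $c=1$. No assumption is made on generators or on complete reducibility under the Virasoro algebra.
\end{abstract}

\section{Introduction}

The classification of rational vertex operator algebras with $c=\tilde c=1$ raises the question of what else occurs at effective central charge $\tilde c=1$ when rationality is dropped and $C_2$-cofiniteness is kept. In this paper we answer the question at all the central charges
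$$c_{1,p}=1-\frac{6(p-1)^2}{p},\qquad p=2,3,\dots$$
Call a vertex operator algebra {\em strongly finite} if it is simple, self-dual, $C_2$-cofinite and of CFT type. We prove that the strongly finite vertex operator algebras with $c=c_{1,p}$ and $\tilde c\le1$ are the fixed point subalgebras $\W(p)^\Gamma$ of the triplet algebra, one for each conjugacy class of finite subgroups $\Gamma\subset PSL_2(\C)$ (Theorem \ref{main}).

The case $p=1$ has a long history. Kiritsis \cite{Ki} studied the possible partition functions by means of the Serre--Stark theorem. Zhang and Dong \cite{ZD} characterized $L(\frac12,0)\otimes L(\frac12,0)$ by comparing the growth of a subalgebra with the growth allowed by modular invariance, and Dong and Jiang \cite{DJ} proved the stronger statement conjectured there. The whole expected list consists of the rank one lattice algebras, their $\Z_2$-orbifolds and three polyhedral orbifolds. Its completeness has recently been established; see Gannon and Rayhaun \cite{GRa}, Carpi, Gaudio and Giorgetti \cite{CGG}, and Xu \cite{X}. Under a positivity assumption, \cite{GRa} also shows that the list does not grow when rationality is weakened to rigidity of the module category.

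The triplet algebras $\W(p)$ of Kausch \cite{Ka} are the basic examples of strongly finite vertex operator algebras which are not rational \cite{AM}. Adamovi\'c, Lin and Milas \cite{ALM} showed that their automorphism group is $PSL_2(\C)$ and introduced the orbifolds $\W(p)^\Gamma$ as logarithmic analogues of the $c=1$ list. These orbifolds are all $C_2$-cofinite by a theorem of Riesen \cite{R}. As far as we know, the completeness of this list was open for every $p\ge2$, including the symplectic fermion value $c=-2$.

The main difficulty is that the Virasoro algebra need not act semisimply. A priori $V$ could be glued together from Verma modules and their duals, which lie outside the Virasoro tensor category of \cite{CJORY,MY}. We deal with this in three steps. First, a homological inequality bounds the Virasoro socle of $V$ from below in terms of the character of $V$. Second, a quantum group argument shows that half of the irreducible modules in the vacuum block cannot occur in this socle. Together with a symmetry of the character, this forces the other half to occur with unbounded multiplicities. Third, a localization argument shows that a single multiplicity larger than $1$ already determines $V$. The last step needs neither $C_2$-cofiniteness nor a bound on $\tilde c$ (Theorem \ref{t3}).

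The use of the Serre--Stark theorem follows \cite{Ki,GRa}. It becomes available in the logarithmic setting through McRae's rigidity theorem \cite{M3} and the unbounded denominators theorem \cite{CDT}. The description of extensions of the Virasoro algebra by commutative $PSL_2$-algebras is taken from \cite{MY}; see \cite{CGG} for $c=1$.

Section 2 contains the inequality for Virasoro modules and recalls the triplet algebra. In Section 3 we study simple vertex operator algebras containing degenerate irreducible Virasoro submodules. In Section 4 we produce such submodules from modular invariance and prove the classification.

\section{Virasoro algebra at central charge $c_{1,p}$}

Throughout the paper $p\ge2$, $c=c_{1,p}$ and $G=PSL_2(\C)$. For a real number $n$ set
$$h(n)=\frac{n^2-(p-1)^2}{4p}.$$
Let $M[n]$ be the Verma module of central charge $c$ and highest weight $h(n)$, and let $L[n]$ be its irreducible quotient. For $r\ge1$ and $1\le s\le p$ we write $L_{r,s}=L[rp-s]$. These are the $L[n]$ with $n\in\Z$, and we call them {\em degenerate}. The following facts are due to Feigin and Fuchs \cite{FF} (see also \cite{IK}).

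\begin{prop}\label{ff}
(i) If $n\notin\Z$, then $M[n]$ is irreducible.

(ii) For an integer $n\ge0$, let $n^+$ be the least integer larger than $n$ and congruent to $\pm n$ modulo $2p$. The nonzero submodules of $M[n]$ form the chain $M[n]\supset M[n^+]\supset M[n^{++}]\supset\cdots$.

(iii) If the three-point function of $L_{2j+1,1}$ with highest weight vectors of weights $h(n)$ and $h'$ is nonzero, then $h'=h(n+2pi)$ for an integer $i$ with $|i|\le j$.
\end{prop}

The chain of the vacuum module is given by
$$n_{2j}=(2j+1)p-1,\qquad n_{2j+1}=(2j+1)p+1\qquad(j\ge0).$$
We put $h_k=h(n_k)$, $M_k=M[n_k]$ and $L_k=L[n_k]$. Thus $h_0=0$, $h_1=1$, $h_2=2p-1$, and
$$L_{2j}=L_{2j+1,1},\qquad L_{2j-1}=L_{2j,p-1}.$$
The Virasoro operators are denoted by $L(m)$.

By an {\em ordinary} module we mean a Virasoro module of central charge $c$ which is a direct sum of finite dimensional $L(0)$-eigenspaces with eigenvalues in $\Z_{\ge0}$. Extension groups are taken in the category of all $L(0)$-diagonalizable modules of central charge $c$. Let $\n$ and $\n^-$ be spanned by the $L(m)$ with $m>0$ and $m<0$ respectively. By Shapiro's lemma
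$$\Ext^i(M[n],N)=H^i(\n,N)_{h(n)}.$$
For ordinary $N$ this space is finite dimensional and depends only on the part of $N$ of weight at most $h(n)$. The cohomology $H^i(\n,L[m])$ is the graded dual of $H_i(\n^-,L[m])$, and Proposition \ref{ff} gives a $U(\n^-)$-free resolution of $L[m]$ with at most two terms. So for $m,n\ge0$,
\begin{equation}\label{ext}
\Ext^i(M[n],L[m])=\begin{cases}\C& i=0,\ n=m,\\ \C& i=1,\ m\in\Z,\ n=m^+,\\ 0&\text{otherwise}\end{cases}
\end{equation}
(cf. \cite{BNW}).

For an ordinary module $N$, write $H^i_k(N)=\Ext^i(M_k,N)$ and
$$a_k(N)=[N:L_k]-[N:L_{k-1}],$$
where the last term is zero for $k=0$. By (\ref{ext}), $H_k^i(N)=0$ for $i\ge2$, and
$$\dim H^0_k(N)-\dim H^1_k(N)=a_k(N).$$
The sequence $0\to M_{k+1}\to M_k\to L_k\to0$ now shows that
$$F_k(N):=\Ext^2(L_k,N)=\operatorname{coker}\big(H^1_k(N)\to H^1_{k+1}(N)\big)$$
is a right exact functor, and that
\begin{equation}\label{euler}
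\dim\Hom(L_k,N)+\dim F_k(N)\ge a_k(N)-a_{k+1}(N).
\end{equation}
Moreover $\dim F_k(L_k)=1$, and $F_k(N)=0$ if $[N:L_k]=0$.

\begin{lem}\label{l2.2} $F_k(M_{k-1})=0$ for $k\ge1$.
\end{lem}

\begin{proof}
Let $v_k,v_{k+1}\in M_{k-1}$ be the singular vectors of weights $h_k,h_{k+1}$. They are unique up to scalars. As $a_{k+1}(M_{k-1})=0$, the space $H^1_{k+1}(M_{k-1})$ is one-dimensional. So it suffices to show that $H^1_k(M_{k-1})\to H^1_{k+1}(M_{k-1})$ is nonzero.

We deform over $\C[[\e]]$. Put $t=p+\e$, take the central charge $13-6t-6t^{-1}$, and let
$$h_{r,s}(t)=\frac{(rt-s)^2-(t-1)^2}{4t}.$$
Let $r,s$ be the positive integers with $rp-s=n_k$ and $rp+s=n_{k+1}$. Let $\tilde M_j$ be the Verma module over $\C[[\e]]$ of highest weight $h_j-h_k+h_{r,s}(t)$. Since $\tilde M_k$ has a singular vector at level $rs$, the embedding $M_{k+1}\to M_k$ lifts to $\tilde M_{k+1}\to\tilde M_k$. Hence the connecting maps
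$$\partial:H^0_j(M_{k-1})\to H^1_j(M_{k-1})\qquad(j=k,k+1)$$
of the sequence $0\to M_{k-1}\to\tilde M_{k-1}/\e^2\tilde M_{k-1}\to M_{k-1}\to0$ commute with restriction from $M_k$ to $M_{k+1}$. In particular $\partial v_k$ is sent to $\partial v_{k+1}$, up to a nonzero scalar.

Suppose that $\partial v_{k+1}=0$. Then $v_{k+1}$ has a homogeneous lift $v\in\tilde M_{k-1}$ with $\n v\subset\e^2\tilde M_{k-1}$. Let $v'$ be any homogeneous lift of $v_k$, and let $P$ be the number of partitions of $h_{k+1}-h_k$. The level $h_{k+1}-h_{k-1}$ of $\tilde M_{k-1}$ has a basis which includes $v$ and $P-1$ vectors $u_iv'$ with $u_i\in U(\n^-)$. For any vectors $w$ and $uv'$ at this level, the Shapovalov form satisfies
$$(uv',w)\in(\e),\qquad (v,w)\in(\e^2),\qquad (v,uv')=(u^\dagger v,v')\in(\e^3).$$
As $v$ has the form $uv'+\e w$, we also have $(v,v)\in(\e^3)$. So the Gram matrix remains integral when $v$ is divided by $\e^{3/2}$ and each $u_iv'$ by $\e^{1/2}$. Its determinant therefore vanishes to order at least $P+2$.

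On the other hand, exactly two factors of the Kac determinant at this level vanish at $\e=0$. They belong to the pairs $(r',s')$ with $r'p-s'=\pm n_{k-1}$ and $r'p+s'=n_k$ or $n_{k+1}$, and their exponents are $P$ and $1$. We have
$$4p^2\,\frac{dh_{r',s'}}{dt}(p)=(r'p-s')(r'p+s')-(p^2-1).$$
The numbers $\pm n_{k-1}n_k$ and $\pm n_{k-1}n_{k+1}$ differ from $n_kn_{k+1}$, so both factors have simple zeros. The order of the determinant is thus $P+1$, a contradiction.
\end{proof}

\begin{thm}\label{t2} For every ordinary module $N$ and every $k\ge0$,
$$\dim\Hom(L_k,N)+\dim\Hom(N,L_k)\ge a_k(N)-a_{k+1}(N).$$
\end{thm}

\begin{proof}
By (\ref{euler}) it is enough to show that every nonzero $\phi\in F_k(N)^*$ is pulled back from $F_k(L_k)^*$ along a homomorphism $N\to L_k$. Whether $\phi$ restricts to zero on a submodule depends only on the weight spaces up to $h_{k+1}$. By right exactness there is a largest submodule on which $\phi$ restricts to zero, and $\phi$ descends to the quotient by it. So we may assume that $\phi$ has nonzero restriction to every nonzero submodule of $N$. We must prove that $N\cong L_k$.

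Every nonzero submodule has $L_k$ as a composition factor, and so meets the finite dimensional space $N_{h_k}$. It therefore contains an irreducible submodule, necessarily a copy of $L_k$. There is only one such copy in $N$, since $\phi$ would vanish on some diagonal in $L_k\oplus L_k$. Thus $L_k$ lies in every nonzero submodule.

Suppose that $N\ne L_k$, and take a nonzero map $f:M[n]\to N/L_k$ with $n\ge0$. If $f$ lifts to $N$, the image of the lift contains $L_k$ properly. Then $M[n]=M_j$ with $j<k$, and $N$ contains a nonzero quotient of $M_{k-1}$. By Lemma \ref{l2.2}, $\phi$ vanishes on this submodule, a contradiction. If $f$ does not lift, its image in $\Ext^1(M[n],L_k)$ is nonzero. By (\ref{ext}), $n=n_{k+1}$ and the map $H^1_{k+1}(L_k)\to H^1_{k+1}(N)$ is zero. Then $\phi$ vanishes on $L_k$, again a contradiction.
\end{proof}

We now recall the tensor structure. Let $\cO$ be the category of Virasoro modules of finite length with degenerate composition factors. These are the $C_1$-cofinite grading-restricted generalized modules for the vertex operator algebra $L_0$, and they form a rigid braided tensor category \cite{CJORY,MY}. The tensor product $\bt$ extends to unions of objects of $\cO$. A conformal extension of $L_0$ which is such a union is a commutative algebra in the extended category, and is determined by this algebra \cite{HKL,CMY1}.

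\begin{prop}\label{cat}
(i) {\rm\cite{GN}} The category of finite dimensional weight modules for Lusztig's divided power quantum group of $\mathfrak{sl}_2$ at $e^{\pi i/p}$ is braided equivalent to a full subcategory of $\cO$ closed under subquotients. The braiding is given by the standard $R$-matrix or its reverse. The irreducible module of highest weight $(r-1)p+s-1$ corresponds to $L_{r,s}$.

(ii) {\rm\cite{MY,ALM}} The direct sums of the $L_{2j}$ form a symmetric tensor subcategory equivalent to $\Rep G$, with $L_{2j}$ corresponding to the representation of dimension $2j+1$. The triplet algebra $\W(p)$ corresponds to the coordinate ring $\C[G]$, and $\W(p)^\Gamma$ to $\C[G/\Gamma]$.

(iii) {\rm\cite{AM,FGST}} $\W(p)$ is strongly finite, and its irreducible modules are direct sums of degenerate irreducible Virasoro modules. The lattice algebra gives an exact sequence of $\W(p)$-modules
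$$0\to\W(p)\to V_{\sqrt{2p}\Z}\to X\to0,$$
and $L(1)$ is nonzero on its weight one space. The module $X$ is irreducible. It carries an action of $SL_2(\C)$ compatible with the action on $\W(p)$, and its lowest weight space $X_1$ is the standard representation.
\end{prop}

The kernel of $L(1)$ in (iii) is a line in $X_1$, which is an isomorphism invariant of the middle term. Twisting by automorphisms moves this line by the standard action of $G$ on $\mathbb P^1$. This action is transitive and faithful. Hence
\begin{equation}\label{faith}
\text{each $g\ne1$ in $G$ changes the isomorphism class of some $\W(p)$-module.}
\end{equation}

\section{Vertex operator algebras with degenerate Virasoro submodules}

In this section $V$ is a simple vertex operator algebra of CFT type with central charge $c_{1,p}$. It need not be $C_2$-cofinite. Submodules are Virasoro submodules unless stated otherwise.

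For submodules $D,N$ of $V$, let $DN$ be the span of all $u_mv$ with $u\in D$, $v\in N$ and $m\in\Z$. It is a submodule, and $DN=ND$ by skew symmetry. Since $V$ is simple, $Y(u,z)v\ne0$ for nonzero $u,v$, and $DV=V$ for $D\ne0$ (see \cite{LL}).

\begin{lem}\label{l3.1} If $L_{r,s}$ is a submodule of $V$, then $s=1$ and $r$ is odd.
\end{lem}

\begin{proof}
Call the submodule $L$. Each power $L^m$ is a nonzero quotient of $L^{\bt m}$. By Proposition \ref{cat}(i), the subalgebra generated by $L$ and the conformal vector corresponds to an associative module algebra $A$ for the quantum group, whose product is invariant under the braiding. We regard $L$ as the irreducible submodule of $A$ of highest weight $\lambda=(r-1)p+s-1$. Let $v\in L$ be a lowest weight vector. We claim that $v^2\ne0$.

By Zorn's lemma, choose $I$ maximal among the weight graded two-sided ideals of $A$ which are stable under the divided powers $E^{(i)}$ and contain no power $L^m$. The $E^{(i)}v$ span $L$, so $v\notin I$. Let $d$ be maximal such that $w=E^{(d)}v\notin I$. Then $E^{(i)}w\in I$ for all $i>0$.

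Each term of the $R$-matrix other than the leading one applies some $E^{(i)}$ with $i>0$ to one fixed tensor factor. Placing $w$ in that factor, we find that modulo $I$ it commutes with every weight vector up to a nonzero scalar. So $J=I+Aw$ is a stable two-sided ideal, and $J^2\subset I+Aw^2$. By maximality $J$ contains a power of $L$. Hence so does $J^2$, and $w^2\notin I$. The coproduct formula shows that $E^{(2d)}(v^2)$ is congruent modulo $I$ to a nonzero multiple of $w^2$. This proves the claim.

The braiding multiplies $v\otimes v$ by $\zeta^{\lambda^2}$, where $\zeta^2=e^{\pm\pi i/p}$. So $\zeta^{\lambda^2}=1$, and in particular $2p$ divides $\lambda^2$. Also $h(rp-s)$ is an integer, and $rp-s=(2r-1)p-(\lambda+1)$. Thus
$$0\equiv(rp-s)^2-(p-1)^2\equiv\lambda^2+2\lambda\pmod{2p}.$$
It follows that $p$ divides $\lambda$, that is, $s=1$.

If $r$ were even, the integrality of $h(rp-1)=\frac14(r-1)((r+1)p-2)$ would give $p\equiv2\pmod4$. Then $\zeta^{\lambda^2}=e^{\pm\pi i(r-1)^2p/2}=-1$, a contradiction.
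\end{proof}

Let $B$ be the sum of all degenerate irreducible submodules of $V$. By Lemma \ref{l3.1} and Proposition \ref{cat}(ii), $B$ is a vertex operator subalgebra. It corresponds to a commutative algebra $R$ with a rational action of $G$, and $R^G=\C$.

Products of nonzero $G$-submodules of $R$ are nonzero. As $G$ is connected, the minimal primes of a finitely generated $G$-subalgebra of $R$ are $G$-stable, and some product of them is zero. So one of them is zero. Hence $R$ is an integral domain.

We want to divide by elements of $R$ inside $V$. Since $V$ need not be a union of objects of $\cO$, we first approximate it by such unions. The block decomposition (see \cite{IK}) gives $V=V^0\oplus V^1$, where all composition factors of $V^0$ are degenerate and none of $V^1$ is. Let $V^{>d}$ be the largest submodule of $V^0$ all of whose weights exceed $d$.

\begin{lem}\label{l3.2} Let $D\subset B$ be a nonzero submodule of finite length.

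(i) $DV^0=V^0$.

(ii) For each $d$, we have $DV^{>d'}\subset V^{>d}$ for all large $d'$.

(iii) For each $d$ and all large $d'$, every submodule $N\subset V^0$ with $DN\subset V^{>d'}$ is contained in $V^{>d}$.

(iv) $V^0/V^{>d}$ is a union of objects of $\cO$.
\end{lem}

\begin{proof}
Consider a surjective intertwining operator $\mathcal Y$ from $L_{2j}\times N$ to $N'\neq0$, where $N,N'$ are ordinary. Let $w'$ be a nonzero functional on the lowest weight space of $N'$. Choose $w\in N$ of least weight such that $\langle w',\mathcal Y(\cdot,z)w\rangle\ne0$. By the commutator formula $w\notin\n^-N$, so $w$ has weight $h(n)$ for a composition factor $L[n]$ of $N$. By minimality, $w$ behaves as a highest weight vector in this three-point function. Proposition \ref{ff}(iii) shows that the lowest weight of $N'$ is $h(n+2pi)$ with $|i|\le j$.

Applied to the projections onto $V^0$ and $V^1$, this gives $DV^0\subset V^0$ and $DV^1\subset V^1$. Now (i) follows from $DV=V$. Applied to $N=V^{>d'}$, it gives (ii).

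For (iii), consider the vectors $v\in\bigoplus_{h\le d}V_h$ such that $u_mv\in V^{>d'}$ for all $u\in D$ and all $m$. They form finite dimensional spaces which decrease with $d'$ and have zero intersection. So these spaces vanish for large $d'$.

For (iv), we show that every finitely generated submodule $N\subset V^0$ has a submodule of finite colength contained in $V^{>d}$. The module $N$ has a finite filtration with highest weight quotients, and we use induction on its length. Let $N'$ be the penultimate term, and let $N''\subset N'\cap V^{>d}$ have finite colength in $N'$. If $N/N'$ has finite length we are done. Otherwise $N/N'$ is a Verma module, and it has submodules $M[n]$ of finite colength with $n$ arbitrarily large. For large $n$ we have $\Ext^1(M[n],N'/N'')=0$ by (\ref{ext}), so $M[n]$ lifts to $N/N''$. The preimage of this lift in $N$ is the required submodule.
\end{proof}

\begin{lem}\label{l3.3} Every finite dimensional rational $G$-submodule of the fraction field of $R$ is contained in $R$.
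\end{lem}

\begin{proof}
The sum of all such submodules is a commutative $G$-algebra without zero divisors. Let $\tilde B\supset B$ be the corresponding commutative algebra of Virasoro modules, and let $C\subset\tilde B$ be an irreducible submodule. We must show that $C\subset B$. The common denominators of $C$ form a nonzero $G$-stable ideal of $R$. So there is an irreducible submodule $E\subset B$ with $EC\subset B$. Put $D=E+EC+E(EC)\subset B$.

Fix $d_0$. By Lemma \ref{l3.2} we can choose $d_0<d_1<\dots<d_4$ so that $DV^{>d_{i+1}}\subset V^{>d_i}$, and so that $EN\subset V^{>d_2}$ implies $N\subset V^{>d_1}$ for submodules $N\subset V^0$. Set $Q_i=V^0/V^{>d_i}$. The vertex operators of $V$ induce morphisms $D\bt Q_{i+1}\to Q_i$, and these inherit associativity from $V$. The morphism $E\bt Q_4\to Q_3$ is onto. Let $K$ be its kernel, and consider
$$f:C\bt E\bt Q_4\to EC\bt Q_4\to Q_3.$$

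There are two morphisms $E\bt C\bt E\bt Q_4\to Q_2$. The first applies $f$ and then lets $E$ act. The second applies $E\bt Q_4\to Q_3$, multiplies the first two factors, and then lets $EC$ act. They are equal, because both come from the action of the triple product $E\bt C\bt E\to B$. The second vanishes on $E\bt C\bt K$. Hence $E$ carries $f(C\bt K)$ to zero in $Q_2$. By the choice of $d_2$, the image of $f(C\bt K)$ in $Q_1$ is zero. So $f$ induces a morphism
$$\bar f:C\bt Q_3\to Q_1.$$
The action of $E$ after $\bar f$ agrees with the action of $EC$, as a morphism $E\bt C\bt Q_3\to Q_0$.

Compose $\bar f$ with the unit $L_0\to Q_3$, and let $y\in C$ be a highest weight vector, of weight $h$. We obtain $y'\in V_h$ such that
$$u_my'\equiv u_my\pmod{V^{>d_0}}\qquad(u\in E,\ m\in\Z).$$
The solutions $y'$ form a nonempty affine subspace of $V_h$, which decreases as $d_0$ grows. So some $y'$ satisfies $u_my'=u_my$ for all $u\in E$ and all $m$.

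Since $E$ is a submodule, the commutator formula gives $u_mxy'=u_mxy$ for every $x$ in the enveloping algebra of the Virasoro algebra. If $xy=0$, then $xy'=0$ by the simplicity of $V$. Thus $y\mapsto y'$ defines a homomorphism $\iota:C\to V$, whose image lies in $B$. The difference between $\iota$ and the inclusion $C\to\tilde B$ has image annihilated by $E$. So the difference is zero, and $C\subset B$.
\end{proof}

\begin{thm}\label{t3} Let $V$ be a simple self-dual vertex operator algebra of CFT type with central charge $c_{1,p}$. If $\dim\Hom(L_{r,s},V)\ge2$ for some $r,s$, then $V\cong\W(p)^\Gamma$ for a finite subgroup $\Gamma\subset G$.
\end{thm}

\begin{proof}
We first identify $B$. By Lemma \ref{l3.3}, the $G$-invariants in the fraction field of $R$ are the constants. By Rosenlicht's theorem, the spectrum of a finitely generated $G$-subalgebra $R'\subset R$ has a dense orbit $G/\Gamma$. Using Lemma \ref{l3.3} again, we get $R'\subset\C[G/\Gamma]\subset R$.

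Choose $R'$ to contain two copies of some irreducible representation. A closed subgroup of $G$ of positive dimension contains a torus or a unipotent one-parameter subgroup, so it fixes at most a line in each irreducible representation. Hence $\Gamma$ is finite. Enlarging $R'$ replaces $\Gamma$ by a subgroup, so $R=\C[G/\Gamma]$ when $|\Gamma|$ is minimal. By Proposition \ref{cat}(ii), $B\cong\W(p)^\Gamma$.

It remains to prove that $V=B$. The algebra $B$ is simple and self-dual, so $V=B\oplus B^\perp$ as a $B$-module. It is $C_2$-cofinite by \cite{R}, so its category $\Rep B$ of grading-restricted generalized modules is rigid by \cite[Theorem 1.3]{M3}. By \cite{M1}, the modules in $\Rep B$ for the algebra $\W(p)$ form a braided $\Gamma$-crossed category $\cD=\bigoplus_{g\in\Gamma}\cD_g$, where $\cD_g$ consists of the $g$-twisted modules. Moreover, induction identifies $\Rep B$ with the $\Gamma$-equivariant objects of $\cD$, and its inverse takes $\Gamma$-invariants. Let $A=\bigoplus_gA_g$ be the algebra in $\cD$ induced from $V$.

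We have $A_1=\W(p)\oplus N$, where $N$ is an equivariant untwisted $\W(p)$-module and $N^\Gamma\subset B^\perp$. By Proposition \ref{cat}(iii), $N$ has a finite filtration whose quotients are sums of degenerate irreducible Virasoro modules. If $N\ne0$, then $N^\Gamma$ is nonzero and so contains such an irreducible module. This contradicts the definition of $B$. Thus $A_1=\W(p)$ is the unit of $\cD$.

Since $V$ is self-dual, the product of $V$ followed by the projection onto $B$ is a nondegenerate pairing in $\Rep B$. Therefore the product $e:A_{g^{-1}}\bt A_g\to A_1$ is the evaluation of a duality in $\cD$. Let $i:A_1\to A_g\bt A_{g^{-1}}$ be the coevaluation, and let $m:A_g\bt A_{g^{-1}}\to A_1$ be the product. Associativity says that $1\bt e=m\bt1$ on $A_g\bt A_{g^{-1}}\bt A_g$. So
$$1_{A_g\bt A_{g^{-1}}}=(1\bt e\bt1)(1\bt1\bt i)=(m\bt1\bt1)(1\bt1\bt i)=i\circ m.$$
If $A_g\ne0$, it follows that $A_g\bt A_{g^{-1}}\cong A_1$. For any $\W(p)$-module $Z$, the crossed braiding gives
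$$Z\bt A_g\cong A_g\bt Z\cong g(Z)\bt A_g,$$
and hence $Z\cong g(Z)$. By (\ref{faith}), $g=1$. Thus $A=\W(p)$ and $V=B$.
\end{proof}

\section{Characterization of $\W(p)^\Gamma$}

A strongly finite vertex operator algebra has finitely many irreducible modules, and their lowest weights are rational \cite{Mi}. If $\lambda_{\min}$ is the least of these weights, the effective central charge is $\tilde c=c-24\lambda_{\min}$. Until Theorem \ref{main}, $V$ is strongly finite with $c=c_{1,p}$ and $\tilde c\le1$. The last condition means that all weights of all $V$-modules are at least $h(0)$.

For $N\in\Rep V$ let $\chi_N(\tau)=\sum_h(\dim N_h)q^{h-c/24}$, where $q=e^{2\pi i\tau}$ and $N_h$ is the generalized weight space. Let $\eta$ be the Dedekind eta function. The Verma module $M[n]$ has character $q^{n^2/4p}/\eta$, and we write
$$\eta(\tau)\chi_N(\tau)=\sum_{n\ge0}a_N(n)\,q^{n^2/4p},$$
where $n$ runs over a discrete set of real numbers. If $n\notin\Z$, then $[N:L[n]]=a_N(n)$. If $n\in\Z$, then $[N:L[n]]$ is the sum of the $a_N(m)$ over $0\le m\le n$ with $m\equiv\pm n\pmod{2p}$. In particular $a_V(n_k)=a_k(V)$.

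By \cite{M3}, $\Rep V$ is a possibly non-semisimple modular tensor category. Let $P_X$ be the projective cover of an irreducible module $X$. Put $\mathcal A=\End_V(\bigoplus_XP_X)$, and let $e_X\in\mathcal A$ be the projection onto $P_X$. The nilpotent part $\nu$ of $L(0)$ and the open Hopf link operator $\Phi_N$ of a module $N$ are central in $\mathcal A$. We use the following results.

\begin{prop}\label{mod}
(i) {\rm\cite{Mi,M2}} There is a symmetric linear form $t$ on $\mathcal A$ such that for all $N\in\Rep V$,
\begin{equation}\label{S}
\chi_N(-1/\tau)=\sum_Xt\big(e_X\Phi_Ne^{2\pi i\tau\nu}\big)\,\chi_X(\tau).
\end{equation}

(ii) {\rm\cite{GRu}} The algebra $\mathcal A$ is symmetric. If $P$ is projective, then $\Phi_P$ lies in the Higman ideal $\{\sum_ib_iab^i\mid a\in\mathcal A\}$, where $\{b_i\}$ and $\{b^i\}$ are dual bases for a symmetrizing form.

(iii) {\rm\cite{CDT}} Consider a holomorphic vector valued modular form of even weight for $PSL_2(\Z)$ on which $\tau\mapsto\tau+1$ acts diagonalizably. Any component with expansion in $\Z[[q^{1/m}]]$ for some $m$ is a modular form for a congruence subgroup.
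\end{prop}

Part (i) is the value at the vacuum vector of two statements about trace functions. The $S$-transform of the trace function of $V$ is a sum of pseudo-trace functions \cite{Mi}, and that of $N$ is obtained from it by inserting $\Phi_N$ \cite{M2}. The result has the form (\ref{S}) because taking the generalized weight $h$ space is the functor represented by $\bigoplus_XP_X^{\oplus\dim X_h}$.

\begin{lem}\label{l4.2} There are positive numbers $\alpha_0,\dots,\alpha_l$, linearly independent over $\Q$, with $\alpha_i^2\in\Q$ and $\alpha_0^{-1}\in\Z$, such that for every $N\in\Rep V$ the function $a_N$ is supported on $\Sigma=\bigcup_i\Z\alpha_i$. Moreover $a_N(n)=O(n)$ as $n\to\infty$.
\end{lem}

\begin{proof}
Let $P$ be projective. Write $t(x)=t_0(zx)$ with $t_0$ symmetrizing and $z$ central, and write $z\Phi_P=\sum_ib_iab^i$. Then $t(x\Phi_P)$ is the trace of $u\mapsto xua$ on $\mathcal A$. Decomposing $\mathcal A$ into generalized eigenspaces for right multiplication by $a$, we see that $x\mapsto t(x\Phi_P)$ is a linear combination of characters of projective $\mathcal A$-modules. It vanishes on the nilpotent ideal $\nu\mathcal A$, and its value at $e_X$ has the form $\sum_Y\kappa_Y[P_Y:X]$ with constants $\kappa_Y$. By (\ref{S}),
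$$\chi_P(-1/\tau)=\sum_Y\kappa_Y\chi_{P_Y}(\tau).$$
Each $\chi_{P_Y}$ is an eigenvector for $\tau\mapsto\tau+1$. So the projective characters span a representation of $PSL_2(\Z)$.

Applying Proposition \ref{mod}(iii) to the functions $\eta^{24}\chi_{P_Y}$, we find that $\chi_P$ is invariant under some principal congruence subgroup $\Gamma(m)$. Since $\tilde c\le1$, the form $\eta\chi_P$ is holomorphic at every cusp. So $(\eta\chi_P)(24m\tau)$ is a holomorphic modular form of weight $\frac12$ for some $\Gamma_1(m')$. By the Serre--Stark theorem \cite{SS}, it is a finite sum of series $\sum_{j\in\Z}\psi(j)q^{dj^2}$ with $d$ a positive integer and $\psi$ periodic.

Thus $a_P$ is bounded and is supported on finitely many lattices $\Z\alpha$ with $\alpha^2\in\Q$. Take these lattices for all the $P_Y$, add $\Z$, and merge commensurable ones. This gives $\Sigma$, since square roots of distinct squarefree integers are linearly independent. The multiplicities $[P:L[n]]$ vanish outside $\Sigma$ and are $O(n)$. Every $N$ is a quotient of a projective module, and the lemma follows.
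\end{proof}

Extend $a=a_V$ to an even function on the real line. The next lemma says that positive and negative $n$ are governed by the same polynomials. Its proof is of a kind familiar from the study of Poisson summation formulas (cf. \cite{LO}).

\begin{lem}\label{l4.3} There is a positive integer $T$ such that $a$ agrees with a polynomial on each nonzero coset of $2pT\Z$ in $\Z$.
\end{lem}

\begin{proof}
By Lemma \ref{l4.2}, $\mu_N=\frac12\sum_{n\ge0}a_N(n)(\delta_n+\delta_{-n})$ is an even tempered distribution. For $g_\tau(x)=e^{\pi i\tau x^2/2p}$ we have $\langle\mu_N,g_\tau\rangle=\eta(\tau)\chi_N(\tau)$. We use the Fourier transform
$$\hat f(y)=(2p)^{-1/2}\int f(x)e^{-\pi ixy/p}\,dx,$$
for which $\hat g_\tau=(-i\tau)^{-1/2}g_{-1/\tau}$. By (\ref{S}) there are polynomials $f_X$ such that
$$\langle\hat\mu_V,g_\tau\rangle=\eta(\tau)\chi_V(-1/\tau)=\sum_Xf_X(\tau)\langle\mu_X,g_\tau\rangle.$$
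The operator $D=\frac{p}{\pi ix}\frac{d}{dx}$ is continuous on even Schwartz functions, and $Dg_\tau=\tau g_\tau$. The $g_\tau$ span a dense subspace of the even Schwartz functions, because their $\tau$-derivatives at $\tau=i$ span the even Hermite functions. Hence $\hat\mu_V=\sum_X\mu_X\circ f_X(D)$ on even functions. So $\hat\mu_V$ is a sum of derivatives of bounded order of delta functions at points of $\Sigma$.

Put $\lambda_i=2p/\alpha_i\in\Q\alpha_i$ and $T=\alpha_0^{-1}$. For large $m$, the function $\prod_j(e^{\pi i\lambda_jy/p}-1)^m$ annihilates $\hat\mu_V$. Equivalently,
$$\Delta_{\lambda_0}^m\cdots\Delta_{\lambda_l}^m\,\mu_V=0,\qquad\text{where }\Delta_\lambda f(x)=f(x+\lambda)-f(x).$$
Take the mass of this measure at an integer $n\notin\lambda_0\Z$. By linear independence, a point $n+\sum_ij_i\lambda_i$ with integers $j_i$ lies in $\Sigma$ only if $j_1=\dots=j_l=0$. So $(\Delta_{\lambda_0}^ma)(n)=0$. As $\lambda_0=2pT$, this is the assertion.
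\end{proof}

The following is a version of the growth argument of \cite{ZD}.

\begin{lem}\label{l4.4} $V_1=0$.
\end{lem}

\begin{proof}
Otherwise self-duality gives $J\in V_1$ with $J_1J=\vac$ and $L(1)J=0$. The modes of $J$ form a Heisenberg algebra. If $\Omega\subset V$ is the space killed by the positive modes, then $\eta\chi_V=q^{(1-c)/24}\sum_h(\dim\Omega_h)q^h$. Let $\omega$ be the conformal vector. The vector $\omega-\frac12J_{-1}J$ commutes with $J$, and its modes $L'(m)$ form a Virasoro algebra of central charge $c-1\ne0$. So $L'(-h)\vac$ is a nonzero vector of $\Omega_h$ for every integer $h\ge2$. But by Lemma \ref{l4.2}, only $O(\sqrt H)$ of the spaces $\Omega_h$ with $h\le H$ are nonzero. This is impossible.
\end{proof}

\begin{lem}\label{l4.5} The numbers $b_k=\dim\Hom(L_k,V)$ are unbounded.
\end{lem}

\begin{proof}
Since $V$ is self-dual, Theorem \ref{t2} gives
\begin{equation}\label{ineq}
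2b_k\ge a(n_k)-a(n_{k+1}).
\end{equation}
For $j\in\Z$ set
$$\gamma(j)=a(2jp-p+1)-a(2jp+p-1).$$
This function is odd because $a$ is even. For $j\ge1$ it equals $a(n_{2j-1})-a(n_{2j})$. By Lemma \ref{l3.1} we have $b_{2j-1}=0$. So (\ref{ineq}) shows that $\gamma(j)\le0$ for $j>0$, and hence $\gamma(j)\ge0$ for $j<0$. Also $[V:L_0]=1$, and $[V:L_1]=0$ by Lemma \ref{l4.4}. Therefore
$$\gamma(1)=-1-[V:L_2]<0.$$

As $p-1$ is not divisible by $2p$, Lemma \ref{l4.3} shows that $\gamma$ is a polynomial on $1+T\Z$. By the signs just found, this polynomial is not constant, and it tends to $-\infty$ at least linearly as $j\to+\infty$. So there is $\delta>0$ with $\sum_{j=1}^J\gamma(j)\le-\delta J^2$ for large $J$. Summing (\ref{ineq}) over even $k$ and using Lemma \ref{l4.2}, we obtain
$$2\sum_{j=0}^Jb_{2j}\ge a(n_0)-a(n_{2J+1})-\sum_{j=1}^J\gamma(j)\ge\delta J^2-O(J).$$
Hence the $b_{2j}$ are unbounded.
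\end{proof}

We can now prove the classification.

\begin{thm}\label{main} Let $p\ge2$. A vertex operator algebra $V$ is strongly finite with $c=c_{1,p}$ and $\tilde c\le1$ if and only if $V\cong\W(p)^\Gamma$ for a finite subgroup $\Gamma$ of $PSL_2(\C)$. The group $\Gamma$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$, and it is determined by $V$ up to conjugacy. All these algebras have $\tilde c=1$, and none is rational.
\end{thm}

\begin{proof}
Necessity follows from Lemma \ref{l4.5} and Theorem \ref{t3}.

Conversely, $\W(p)^\Gamma$ is simple, self-dual and of CFT type, and it is $C_2$-cofinite by \cite{R}. By \cite{M1}, each of its irreducible modules lies in a $g$-twisted $\W(p)$-module for some $g\in\Gamma$. Such a twisted module is a module for the cyclic orbifold $\W(p)^{\langle g\rangle}$. The irreducible modules of the cyclic orbifolds are classified in \cite{ALM,CMY2}, and their lowest weights are of the form $h(n)$ with $n\in\Q$. The value $h(0)$ already occurs for $\W(p)$. So $\tilde c=1$.

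An isomorphism $\W(p)^\Gamma\cong\W(p)^{\Gamma'}$ gives an isomorphism of $G$-algebras $\C[G/\Gamma]\cong\C[G/\Gamma']$, so $\Gamma$ and $\Gamma'$ are conjugate. Finally, the vacuum lies in the image of $L(1)$ in $V_{\sqrt{2p}\Z}$ but not in $\W(p)^\Gamma$. So $\W(p)^\Gamma$ is not a direct summand of its module $V_{\sqrt{2p}\Z}$, and it is not rational.
\end{proof}

The triplet algebra itself can be recognized from a single weight space, as $L(\frac12,0)\otimes L(\frac12,0)$ is in \cite{ZD,DJ}.

\begin{coro} Let $V$ be strongly finite with $c=c_{1,p}$ and $\tilde c\le1$. If $V$ has two linearly independent primary vectors of weight $2p-1$, then $V\cong\W(p)$.
\end{coro}

\begin{proof}
The primary vectors of weight $2p-1$ in $\W(p)$ form the adjoint representation of $G$. A nontrivial element of finite order fixes only a line in it.
\end{proof}

Theorem \ref{main} says nothing about other central charges. We expect that they give no further irrational examples.

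\begin{con} A strongly finite vertex operator algebra with $\tilde c\le1$ is either rational or isomorphic to $\W(p)^\Gamma$ for some $p\ge2$ and some finite $\Gamma\subset PSL_2(\C)$.
\end{con}

The part of Lemma \ref{l4.2} on projective characters does not use the value of $c$. Theorem \ref{t2} does. At the central charges of the minimal models, the submodules of the Verma module of weight zero no longer form a chain, and its proof does not apply.

\end{document}
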